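\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb,microtype}
\usepackage{hyperref}

\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\pP}{{\mathbb P}}
\newcommand{\aA}{{\cal A}}
\newcommand{\CC}{{\cal C}}
\newcommand{\DD}{{\cal D}}
\newcommand{\EE}{{\cal E}}
\newcommand{\JJ}{{\cal J}}
\newcommand{\PP}{{\cal P}}
\newcommand{\VV}{{\cal V}}
\newcommand{\WW}{{\cal W}}
\newcommand{\XX}{{\cal X}}
\newcommand{\sA}{{\mathsf A}}
\newcommand{\sB}{{\mathsf B}}
\newcommand{\sD}{{\mathsf D}}
\newcommand{\sE}{{\mathsf E}}
\newcommand{\sG}{{\mathsf G}}
\newcommand{\sM}{{\mathsf M}}
\newcommand{\sX}{{\mathsf X}}
\newcommand{\sZ}{{\mathsf Z}}
\newcommand{\lag}{\langle}
\newcommand{\rag}{\rangle}
\newcommand{\dd}{{\textup d}}
\newcommand{\vol}{\mathop{\rm vol}\nolimits}
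\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\renewcommand{\Im}{\mathop{\rm Im}\nolimits}

\theoremstyle{plain}
\newtheorem*{mt}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Almost sure polynomial growth of Sobolev norms for the nonlinear Schr\"odinger equation with a small random potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Schr\"odinger equation with a power nonlinearity and a bounded random potential depending on time. On an interval with Dirichlet boundary conditions, we prove that the $H^1$ norm of every non-zero solution almost surely reaches the value $T^\gamma$ by time $T$, for some $\gamma>0$ and all large $T$. The random potential may be arbitrarily small, may have any prescribed finite smoothness, and may decay in time. The same holds in $H^s$, $s>5d/2$, on tori and boxes of any dimension $d\ge2$. The proof is a control argument. By Liouville's theorem, most trajectories of a Galerkin approximation leave a ball in polynomial time. A bilinear feedback and a sparse sequence of kicks force a whole cube of these trajectories to follow the given solution. The feedback is too small to be seen in the law of the potential, and the kicks are few enough to be enumerated. Hence the given solution leaves the ball too.
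\end{abstract}

\tableofcontents

\setcounter{section}{-1}

\section{Introduction}\label{S:0}

This paper concerns the large time behaviour of the nonlinear Schr\"odinger (NLS) equation with a real potential depending on time. In this introduction we restrict ourselves to the problem
\begin{gather}
i\p_t\psi=-\p_{xx}^2\psi+\kappa|\psi|^{2p}\psi+\eta(t,x)\psi,\quad x\in I=(0,\pi),\label{0.1}\\
\psi(t,0)=\psi(t,\pi)=0,\qquad \psi(0,x)=\psi_0(x),\label{0.2}
\end{gather}
where $p\ge1$ is an integer and $\kappa\in\R$. For $\eta=\lag u(t),Q(x)\rag$, this is the bilinear control system whose local exact controllability near the ground state was proved by Duca and Nersesyan~\cite{DN-22}. We ask what happens to its solutions when the potential contains a small random part.

To state the result, let us fix an integer $q\ge1$ and independent random variables $\xi_{nkl}$ uniformly distributed on $[-1,1]$. For $t\in[n-1,n]$, $n\ge1$, we set
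\begin{equation}\label{0.3}
\eta(t,x)=V(t,x)+\e_n\sin^q(\pi t)\sum_{k\ge0,\ l\ge1}\frac{\xi_{nkl}}{(k+l)^{q+4}}\sin(l\pi t)\cos(kx).
\end{equation}
Here $V$ is any deterministic function such that $V$ and $\p_tV$ are continuous and bounded with values in $H^1(I;\R)$. The random part is of class $C^q$ on $\R_+\times I$, with norm $O(\e_n)$ on the $n$-th time interval. If a solution blows up, we set its norm equal to $+\infty$ afterwards. There is no blow-up when $\kappa\ge0$ or $p=1$.

\begin{mt}
For any $p,q\ge1$ and $\kappa\in\R$, there is $\gamma>0$ with the following property. Let $\{\e_n\}$ be a bounded sequence such that $\e_n\ge\e n^{-\gamma}$ for some $\e>0$. Then, for any non-zero $\psi_0\in H^1_0(I)$, the solution of \eqref{0.1}--\eqref{0.3} almost surely satisfies
$$
\sup_{0\le t\le T}\|\psi(t)\|_{H^1}\ge T^\gamma\quad\text{for all sufficiently large $T$}.
$$
\end{mt}

Theorem~\ref{T:2.1} and Corollary~\ref{C:2.2} give a general version. There the equation is posed on a torus or a box of any dimension, the series \eqref{0.3} is replaced by a condition on the law of $\eta$, and the time needed to leave a ball is estimated.

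If $\eta=0$ and $\kappa\ge0$, then every solution is bounded in $H^1$ by conservation of energy, and many solutions are quasi-periodic~\cite{KP-96}. The Main Theorem says that an arbitrarily weak random potential drives the energy of each of them to polynomially large values. Taking $V=\lag u(t),Q(x)\rag$, we see that no open-loop control bounded in $C^1$ can prevent this.

Polynomial growth caused by random potentials was proved for \emph{linear} one-dimensional Schr\"odinger equations by Bourgain~\cite{B-99} and by Erdo\u{g}an, Killip, and Schlag~\cite{EKS-03}. Nersesyan~\cite{N-09} used controllability to obtain unbounded trajectories of linear equations in any dimension. For recent work on the linear case, see Chabert~\cite{C-23} (a deterministic decaying potential) and Hannani, Sohinger, and Staffilani~\cite{HSS-26} (random potentials). For the cubic NLS equation on $\T^2$ without potential, growth along specially constructed solutions is obtained by Colliander et al.~\cite{CKSTT-10} and in the recent preprint of Chen~\cite{C-26}.

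The closest result to ours is Theorem~C of Duca and Nersesyan~\cite{DN-21}. It states that non-zero solutions of the NLS equation on $\T^d$ with a random potential are almost surely unbounded in regular Sobolev spaces. Their noise acts on finitely many Fourier modes, but it takes arbitrarily large values. The proof waits until the noise imitates a large control, and it gives no rate. Global controllability of the NLS equation on the circle has since been established by Nersesyan~\cite{N-26}, also with controls of unrestricted size. To our knowledge, no power lower bound valid for all initial states was known for a nonlinear equation with a bounded random potential.

Our proof starts from Liouville's theorem. A Galerkin approximation of \eqref{0.1} preserves volume, and a short pulse of the potential shifts the current in a definite direction. It follows that the mean volume of the initial states whose trajectories stay in a ball of radius $R$ up to time $T$ decays like $\exp(-TR^{-a})$. The exponent $a$ does not depend on the number of modes. This says nothing yet about a given solution of the PDE. Nearby trajectories may separate exponentially, whereas we need to compare them for a time longer than the number of modes.

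Control is used to remove this instability. The nonlinearity is itself a potential, so the low frequencies of its variation can be cancelled by a bilinear feedback. After a change of variables, what remains conserves the distance between two trajectories, up to a quadratic form with small and summable coefficients. The resulting drift is corrected by occasional kicks, each of which moves one Fourier coefficient by a fixed amount. Kicks preserve volume, and there are so few of them that a union bound over all their possible sequences does not destroy the exponential decay.

Several ingredients have a history. Splitting the linearised equation into a controlled part and a compact part is the idea of~\cite{DN-22}. Hiding a control in the noise is the basis of coupling proofs of mixing for dissipative PDEs; see Hairer~\cite{H-02}, Shirikyan~\cite{S-15}, and Kuksin, Nersesyan, and Shirikyan~\cite{KNS-20}. The counting of kicks is in the spirit of control with limited information~\cite{WB-99}. The change of variables is a Bogoliubov transformation, of the kind used for block diagonalisation in~\cite{FI-19}. What we believe to be new is their combination with Liouville's theorem, in the absence of dissipation. Neither integrability nor the It\^o formula is used.

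Our noise acts on all Fourier modes, so our result does not contain Theorem~C of~\cite{DN-21}. Polynomial growth under a bounded noise acting on finitely many modes is left open. We also do not determine the optimal exponent, and we do not bound the norm from below at every large time.

\subsubsection*{Notation}

\noindent
$\T^d=\R^d/2\pi\Z^d$ carries the normalised Lebesgue measure. We write $\lag f,g\rag=\Re\int f\bar g$, and $\|\cdot\|$ and $\|\cdot\|_r$ are the norms in $L^2$ and $H^r$. Also, $\lag k\rag=(1+|k|^2)^{1/2}$.

\smallskip\noindent
$f_k$ are the Fourier coefficients of $f$, and $|f|_1=\sum|f_k|$, $|f|_\infty=\sup|f_k|$. Thus $|fg|_1\le|f|_1|g|_1$, $|fg|_\infty\le|f|_1|g|_\infty$, and $|f|_1\le C\|f\|_r$ for $r>d/2$.

\smallskip\noindent
$P_N$ is the projection to the frequencies $|k|\le N$, and $P_N^\perp=1-P_N$.

\smallskip\noindent
The matrix of a linear operator is defined by $(\sX f)_k=\sum\sX_{kl}f_l$, and that of an antilinear one by $(\sX f)_k=\sum\sX_{kl}\overline{f_l}$. The word \emph{symmetric} refers to $\lag\cdot,\cdot\rag$.

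\smallskip\noindent
$\|\sX\|_*$ is the supremum of the row and column sums of $|\sX_{kl}|$. It is submultiplicative and bounds the operator norms for $|\cdot|_1$, $\|\cdot\|$, and $|\cdot|_\infty$.

\smallskip\noindent
$\Sigma(\sX)=\sum_{k,l}|\sX_{kl}|$. Both $\Sigma(\sX\sX')$ and $\Sigma(\sX'\sX)$ are at most $\Sigma(\sX)\|\sX'\|_*$.

\smallskip\noindent
$\DD(\eta)$ is the law of $\eta$, and $\|\cdot\|_{\rm var}$ is the total variation norm of a signed measure.

\section{Control of the Galerkin approximation}\label{S:1}

From now on, we consider the equation
\begin{equation}\label{1.1}
i\p_t\psi=-\Delta\psi+F(\psi),\qquad F(\psi)=(\kappa|\psi|^{2p}+\eta)\psi,\qquad x\in\T^d,
\end{equation}
with $\psi(0)=\psi_0\in H^s$. The Dirichlet problem in $(0,\pi)^d$ is identified with the case where states are odd and potentials are even in each variable. In that case, all states and potentials below are understood to have these parities. We fix
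\begin{equation}\label{1.2}
s=1\ \text{ if }d=1,\qquad s>\frac{5d}2\ \text{ if }d\ge2,\qquad \rho=\frac d2+\frac18,
\end{equation}
and an integer $m\ge1$. As $H^s$ is an algebra, Eq.~\eqref{1.1} is locally well-posed in $H^s$. The $L^2$ norm is conserved, and a solution exists as long as its $H^s$ norm stays bounded.

\begin{definition}\label{D:1.1}
Let $R,T\ge1$ be integers. A real random potential $\eta$ satisfies Condition ${\rm H}(R,T)$ if the following properties hold.
\begin{enumerate}
\item[(i)] Almost surely, $\eta$ belongs to $\XX=C^d([0,T];H^s)$ and has norm at most $R$.
\item[(ii)] The restrictions of $\eta$ to the intervals $[n-1,n]$, $1\le n\le T$, are independent.
\item[(iii)] For $1\le n\le T$ and any deterministic potential $\varphi\in C_0^\infty((n-1,n)\times\T^d)$,
$$
\|\DD(\eta+\varphi)-\DD(\eta)\|_{\rm var}\le R\,\|\varphi\|_{C^m}.
$$
\end{enumerate}
\end{definition}

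This condition is assumed throughout the section, and $R$ is always sufficiently large. The letters $C$ and $\theta$ denote positive constants depending only on $d,p,\kappa,s,m$.

Let $H_N$ be the space of states with frequencies $|k|\le N$, and let $D\asymp N^d$ be its real dimension. We use its real orthonormal basis formed by the functions $e^{ik\cdot x}$ (in the Dirichlet case, normalised products of sines) and their multiples by $i$. For a potential $\zeta$, the Galerkin system
\begin{equation}\label{1.3}
i\p_ty=-\Delta y+P_N\big((\kappa|y|^{2p}+\zeta)y\big),\qquad y(0)=y_0\in H_N,
\end{equation}
is Hamiltonian and conserves $\|y\|$. Hence its flow is global and preserves the Lebesgue measure on $H_N$.

We set $h=R^{-2p-1}$ and $t_j=jh$. Let $r=\rho$ or $r=s$, and suppose that the initial state and the potential are bounded by $3R$ in $H^r$. By the Duhamel formula, during a time $h$ the $H^r$ norm of a solution $f$ of \eqref{1.1} or \eqref{1.3} at most doubles, and $e^{-it\Delta}f(t)$ is Lipschitz in $H^r$ with constant $R^C$. In particular,
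\begin{equation}\label{1.4}
\|f(t)-f(t')\|_{r-2\alpha}\le R^C|t-t'|^{\alpha},\qquad 0\le\alpha\le1.
\end{equation}

Given a sequence $v=(v_j)_{1\le j\le T/h}$ in $H_N$, we denote by $y(t;y_0,\zeta,v)$ the right-continuous function that solves \eqref{1.3} between the times $t_j$ and has the jumps $y(t_j)=y(t_j-)+v_j$. We say that it is \emph{confined} if, for $n=0,\dots,T$, the point $y(n)$ belongs to the set
$$
\aA=\{y\in H_N:\ \|y\|_\rho\le3R,\ \|y\|\ge(2R)^{-1}\}.
$$
In Section~\ref{S:1.1}, we show that confined trajectories are rare. In Section~\ref{S:1.2}, we show that one bounded solution of \eqref{1.1} produces many of them.

\subsection{Escape from a ball}\label{S:1.1}

\begin{proposition}\label{P:1.2}
There is an integer $a\ge1$, depending only on $d,p,\kappa,s,m$, such that, for any $N\ge R^a$ and any deterministic sequence $v$,
$$
\int_\aA\pP\{y(\cdot\,;y_0,\eta,v)\text{ is confined}\}\,\dd y_0\le\vol(\aA)\exp(-TR^{-a}).
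$$
\end{proposition}

\begin{proof}
{\it Step 1. A pulse increases the current.} Let $Q=\cos x_1$ and
$$
\JJ(y)=\Im\int\p_1Q\ \bar y\ \p_1y.
$$
This is a bounded quadratic form on $H^{1/2}$. Its derivative at $y$ in the direction $iQy$ equals $\int\sin^2x_1\,|y|^2$. For $y\in\aA$, we have $\|y\|_{L^\infty}\le CR$, so half of the mass of $y$ lies in the set where $|\sin x_1|\ge R^{-5}$. Hence this derivative is at least $R^{-13}$.

Let us fix a non-negative function $\chi\in C_0^\infty(0,1)$ with integral one. For $\delta<h$, we set
$$
\e=\delta^{m+2},\qquad \varphi(t,x)=-\e\delta^{-1}\chi(t/\delta)Q(x).
$$
Then $R\|\varphi\|_{C^m}\le CR\delta\le1/2$. Let $y^1$ and $y^2$ be the solutions of \eqref{1.3} issued from $y_0\in\aA$ with the potentials $\eta$ and $\eta+\varphi$. We have
$$
y^2(t)-y^1(t)=-i\int_0^te^{i(t-t')\Delta}P_N\big(F(y^2)-F(y^1)+\varphi y^2\big)\dd t'.
$$
This gives first $\|y^2-y^1\|_\rho\le CR\e$ on $[0,\delta]$. Using \eqref{1.4} and $\rho\ge5/8$, we then get
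$$
\|y^2(\delta)-y^1(\delta)-i\e Qy_0\|_{1/2}\le\e R^C(\delta^{1/16}+N^{-1/8}).
$$
Moreover, $y^1(\delta)$ and $y^2(\delta)$ are within $R^C\delta^{1/16}$ of $y_0$ in $H^{1/2}$. We take for $\delta^{-1}$ a sufficiently large fixed power of $R$. For $N\ge\delta^{-1}$, we obtain
\begin{equation}\label{1.5}
\JJ(y^2(\delta))-\JJ(y^1(\delta))\ge\tfrac12\e R^{-13}\ge R^{-C}.
\end{equation}

{\it Step 2. A strict contraction.} Let $f\ge0$ be supported in $\aA$ and have norm one in $L^2(H_N)$. Let $f^\zeta$ be its composition with the inverse of the map $y_0\mapsto y(1;y_0,\zeta,v)$, and let $\PP_1f=\E f^\eta$. Since flows and translations preserve volume, $f^\zeta$ has norm one.

Let $g_1$ and $g_2$ be the functions obtained by transporting $f$ up to time $\delta$ with the potentials $\eta$ and $\eta+\varphi$. On their supports, $|\JJ|\le CR^2$. Integrating \eqref{1.5} against $f^2$, we get
$$
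R^{-C}\le\int\JJ\,(g_2^2-g_1^2)\,\dd y\le CR^2\|g_2-g_1\|_{L^2(H_N)}.
$$
After time $\delta$ the two evolutions coincide. Hence, almost surely,
$$
\|f^{\eta+\varphi}-f^\eta\|_{L^2(H_N)}\ge2c,\qquad c=R^{-C}.
$$
So $\eta$ and $\eta+\varphi$ cannot both belong to $B=\{\zeta:\|f^\zeta-\PP_1f\|_{L^2(H_N)}<c\}$. By (iii), the probabilities of these two events differ by at most $1/2$. Thus $\pP\{\eta\in B\}\le3/4$, and
$$
1-\|\PP_1f\|^2_{L^2(H_N)}=\E\|f^\eta-\PP_1f\|^2_{L^2(H_N)}\ge c^2/4.
$$
For a suitable $a$, this gives $\|\PP_1f\|_{L^2(H_N)}\le\exp(-R^{-a})$.

{\it Step 3. Iteration.} The same bound holds for the operator $\PP_n$ associated with the interval $[n-1,n]$. Let $f_0={\mathbf 1}_\aA$ and $f_n={\mathbf 1}_\aA\PP_nf_{n-1}$. By (ii), the integral in the proposition equals $\int f_T$, which is at most $\vol(\aA)^{1/2}\|f_T\|_{L^2(H_N)}$. It remains to apply Step~2 on each of the $T$ intervals.
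\end{proof}

\subsection{Tracking of a bounded solution}\label{S:1.2}

Let us assume that $\|\psi_0\|\ge R^{-1}$ and $\|\psi_0\|_s<R$, and set
$$
\tau_R=\inf\{t\ge0:\|\psi(t)\|_s\ge R\}.
$$
We introduce the parameters
\begin{equation}\label{1.6}
K=R^b,\qquad N_0=K^{b'},\qquad T=N_0^dR^{a+1},
\end{equation}
where $b\ge a+1$ and $b'$ are large integers. The constants $C$ and $\theta$ do not depend on them. The accuracy $\sigma$ of the tracking and an auxiliary exponent $\nu$ are defined by
\begin{align*}
\sigma&=N_0^{-9/8},&\nu&=1/20&&\text{if }d=1,\\
\sigma&=N_0^{-2d-\nu},&\nu&=(s-5d/2)/2&&\text{if }d\ge2.
\end{align*}
In both cases, $\sigma\le N_0^{-d-1/8}$.

Let $\CC\subset H_N$ be the coordinate cube with centre $P_N\psi_0$ and side $2\sigma$. A \emph{kick} is a basis vector multiplied by $\pm\sigma$. Let $\VV$ be the set of sequences $v$ whose terms are sums of kicks, with at most $2D$ kicks in the whole sequence.

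\begin{proposition}\label{P:1.3}
Let $b$ and $b'$ be sufficiently large. Then there are an integer $N\in[N_0,2N_0]$ and an event $\Omega_0$ with $\pP\{\tau_R>T\}\le\pP(\Omega_0)+R^{-2}$ such that, for any $y_0\in\CC$, there is a random potential $\varphi$ with the following properties.
\begin{enumerate}
\item[(a)] On $\Omega_0$, the trajectory $y(\cdot\,;y_0,\eta+\varphi,v)$ is confined for some $v\in\VV$.
\item[(b)] $\|\DD(\eta+\varphi)-\DD(\eta)\|_{\rm var}\le R^{-2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The three lemmas stated in this proof are established in the Appendix.

\smallskip
{\it Step 1. The reference trajectory.} If $t_j<\tau_R$, let $u$ be the solution of \eqref{1.3} on $[t_j,t_{j+1})$ with the potential $\eta$ and $u(t_j)=P_N\psi(t_j)$. Both $u$ and $\psi$ are bounded by $2R$ in $H^s$ on this interval. We set
$$
\epsilon_j=\sup_{t_j\le t<t_{j+1}}|P_N\psi(t)-u(t)|_1,
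$$
and $\epsilon_j=0$ if $t_j\ge\tau_R$.

\begin{lemma}\label{L:1.4}
There is an integer $N\in[N_0,2N_0]$ such that
$$
\E\sum_{j<T/h}\epsilon_j^2\le TR^C\sigma^2N_0^{-2\nu}.
$$
If $d\ge2$, we also have $\epsilon_j\le R^C\sigma N_0^{-\nu}$ for all $j$.
\end{lemma}

We fix this $N$ and let $\Omega_0$ be the event where $\tau_R>T$ and $\sum\epsilon_j^2\le T\sigma^2N_0^{-\nu}$. For large $b'$, the required bound on $\pP\{\tau_R>T\}$ follows from the Markov inequality.

\smallskip
{\it Step 2. The feedback.} We construct $y$ and $\varphi$ successively on the intervals $[t_j,t_{j+1})$ with $t_j<\tau_R$, and set $\varphi=0$ afterwards. Let
$$
w=y-u,\qquad z=\frac{y+u}2,\qquad \varrho=|y|^2-|u|^2=\bar zw+z\bar w .
$$
We have $\kappa(|y|^{2p}-|u|^{2p})=g\varrho$, where $g$ is a real polynomial in $|y|^2$ and $|u|^2$. Let $\sG$ be the self-adjoint operator $P_K^\perp gP_K^\perp$. The feedback that we would like to apply is
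\begin{equation}\label{1.7}
\varphi^*=\sG\varrho-g\varrho=-P_K(g\varrho)-P_K^\perp(g\,P_K\varrho).
\end{equation}
If $y$ solves \eqref{1.3} with $\zeta=\eta+\varphi$, then
\begin{equation}\label{1.8}
i\p_tw=(\Lambda+\sA+\sB)w+P_N\big((\varphi-\varphi^*)z\big),
\end{equation}
where $\Lambda=1-\Delta$ and
\begin{gather*}
\sA w=P_N\big(Uw+z\,\sG(\bar zw)\big),\qquad \sB w=P_N\big(z\,\sG(z\bar w)\big),\\
U=\eta-1+\tfrac12\varphi+\tfrac\kappa2\big(|y|^{2p}+|u|^{2p}\big).
\end{gather*}
The operator $\sA$ is linear, $\sB$ is antilinear, and both are symmetric. When using their matrices, we let them act on all functions with frequencies $|k|\le N$, regardless of parity.

The actual feedback is a smooth sampled version of $\varphi^*$. Let $J$ be a large integer. We choose $\chi_J\in C_0^\infty(0,1)$ with values in $[0,1]$, equal to one on $[J^{-1},1-J^{-1}]$, and with $\|\chi_J\|_{C^m}\le CJ^m$. We divide $[t_j,t_{j+1})$ into $J$ equal parts, and on the part starting at time $t_*$ we set
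\begin{equation}\label{1.9}
\varphi(t)=\chi_J\big(J(t-t_*)/h\big)\,P_J\varphi^*(t_*).
\end{equation}

Our induction hypothesis is
\begin{equation}\label{1.10}
|w(t_j)|_\infty\le5\sigma .
\end{equation}
It holds for $j=0$, since $y_0\in\CC$. Let us show that, on $[t_j,t_{j+1})$,
\begin{equation}\label{1.11}
|w|_\infty\le6\sigma,\qquad\|y\|_\rho\le3R,\qquad\|\varphi\|_\rho+\|\varphi^*\|_\rho\le K^C\sigma\le1.
\end{equation}
As long as the first inequality holds, $\|w\|_\rho\le CN^{\rho+d/2}\sigma\le C$, which gives the second one. Then $|\varphi^*|_\infty$ and $|\varphi|_\infty$ are at most $CR^{2p-1}\sigma$, and the third inequality follows from \eqref{1.7} for large $b'$. Moreover,
\begin{equation}\label{1.12}
|i\p_tw+\Delta w|_\infty\le|F(y)-F(u)+\varphi y|_\infty\le CR^{2p}\sigma.
\end{equation}
Hence $|w|_\infty\le5\sigma+ChR^{2p}\sigma<6\sigma$, and \eqref{1.11} follows by continuity.

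Let us now estimate $\varphi-\varphi^*$. Let $f$ be one of the functions $z$, $g$, $gz$, or their conjugates. By \eqref{1.4} and \eqref{1.12},
\begin{gather*}
|f(t)-f(t')|_1\le R^C|t-t'|^{1/32},\qquad\sum_l\lag l\rag^{1/16}|f_l|\le R^C,\\
|w_l(t)-w_l(t')|\le R^C\sigma\min\{1,\lag l\rag^2|t-t'|\}\le R^C\sigma\lag l\rag^{1/16}|t-t'|^{1/32}.
\end{gather*}
So the coefficients $(fw)_k$ with $|k|\le K$ are H\"older continuous of order $1/32$ with constant $K^C\sigma$. By \eqref{1.7}, so is $\varphi^*$ in the norm $|\cdot|_1$. We also have $|P_J^\perp\varphi^*|_1\le J^{-1/16}K^C\sigma$. None of these constants depends on $J$. Taking for $J$ a sufficiently large fixed power of $K$, we obtain
\begin{equation}\label{1.13}
\int_{t_j}^{t_{j+1}}|\varphi-\varphi^*|_1\,\dd t\le h\sigma K^{-1}.
\end{equation}

\smallskip
{\it Step 3. An almost conserved distance.} Among the three operators in \eqref{1.8}, only $\sB$ changes $\|w\|$. For a symmetric antilinear operator $\sZ(t)$, let
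$$
\sE(\sZ)=\sB+i\p_t\sZ-(\Lambda+\sA)\sZ-\sZ(\Lambda+\sA)+\sZ\sB\sZ .
$$

\begin{lemma}\label{L:1.5}
Assume that \eqref{1.11} holds on $[0,t_{j+1})$ and that $b'$ is large. Then there is a Lipschitz family of symmetric antilinear operators $\sZ(t)$, $0\le t\le t_{j+1}$, preserving $H_N$ and satisfying
$$
\|\sZ\|_*+\Sigma(\sE(\sZ))\le R^CK^{-\theta}
$$
for some $\theta\le1$. For $t>0$, the operator $\sZ(t)$ is given by a formula which does not depend on $j$ and involves only $\eta,\psi,u,y$ on $[0,t)$.
\end{lemma}

For large $b$, we have $\|\sZ\|_*\le1/4$. We set
$$
\sM=(1+\sZ)(1-\sZ)^{-1},\qquad\EE=\lag\sM w,w\rag.
$$
The operator $\sM$ is symmetric and positive. Both $\sM$ and $\sM^{-1}$ are bounded by $5/3$ for the norms $\|\cdot\|$ and $|\cdot|_\infty$.

Let $f=(1-\sZ)^{-1}w$. Since $\sM=2(1-\sZ)^{-1}-1$, we have $\lag(\p_t\sM)w,w\rag=2\lag(\p_t\sZ)f,f\rag$. Since $(1+\sZ)i=i(1-\sZ)$, we have
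$$
\lag\sM w,i(\Lambda+\sA+\sB)w\rag=\lag f,i(1-\sZ)(\Lambda+\sA+\sB)(1-\sZ)f\rag .
$$
The linear part of $(1-\sZ)(\Lambda+\sA+\sB)(1-\sZ)$ is self-adjoint and gives no contribution. Its antilinear part is $\sE(\sZ)-i\p_t\sZ$. Therefore
$$
\p_t\EE=-2\lag i\sE(\sZ)f,f\rag-2\lag\sM w,i(\varphi-\varphi^*)z\rag ,
$$
and so $|\p_t\EE|\le C\sigma^2\Sigma(\sE(\sZ))+CR\sigma|\varphi-\varphi^*|_1$. By \eqref{1.13} and Lemma~\ref{L:1.5},
\begin{equation}\label{1.14}
\EE(t_{j+1}-)-\EE(t_j)\le h\sigma^2R^CK^{-\theta}.
\end{equation}

\smallskip
{\it Step 4. The kicks.} Suppose that $t_{j+1}<\tau_R$. At time $t_{j+1}$, the function $u$ is reset to $P_N\psi(t_{j+1})$. This increases $\EE$ by at most $20\sigma\epsilon_j+2\epsilon_j^2$.

We then repeat the following operation. If $\lag\sM w,e\rag\ge2\sigma$ for some $e$ equal to a basis vector or its opposite, we take the first such $e$ in a fixed order and replace $y$ by $y-\sigma e$. This changes $\EE$ by
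$$
-2\sigma\lag\sM w,e\rag+\sigma^2\lag\sM e,e\rag\le-2\sigma^2 .
$$
As $\EE\ge0$, the procedure stops. At that moment $|\sM w|_\infty\le3\sigma$, which gives \eqref{1.10} at time $t_{j+1}$. We denote by $v_{j+1}$ the sum of the kicks used. This closes the induction.

On $\Omega_0$, the construction runs up to time $T$. Let $\#$ be the total number of kicks. We have $\EE(0)\le2D\sigma^2$. Summing \eqref{1.14} and the jumps of $\EE$, and applying the Cauchy--Schwarz inequality to $\sum\epsilon_j$, we get
$$
2\sigma^2\#\le2D\sigma^2+T\sigma^2R^C\big(K^{-\theta}+N_0^{-\nu/2}\big).
$$
For large $b$ and $b'$, the last term is at most $T\sigma^2R^{-a-2}=\sigma^2N_0^d/R$. Thus $\#\le2D$, that is, $v\in\VV$. By \eqref{1.10}, we have $\|y(n)\|_\rho\le3R$ and
$$
\|y(n)\|\ge\|\psi_0\|-RN^{-s}-CN^{d/2}\sigma\ge(2R)^{-1}.
$$
This proves (a).

\smallskip
{\it Step 5. The law of the controlled potential.}

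\begin{lemma}\label{L:1.6}
Let $\varphi=\sum_\iota c_\iota(\eta)\varphi_\iota$ be a finite sum, where each $\varphi_\iota$ is a potential as in Definition~\ref{D:1.1}\,(iii) vanishing on $[0,r_\iota]$. Assume that $c_\iota$ is a Borel function of the restriction of $\eta$ to $[0,r_\iota]$ and that $|c_\iota|\le c$. Then
$$
\|\DD(\eta+\varphi)-\DD(\eta)\|_{\rm var}\le3cR\sum_\iota\|\varphi_\iota\|_{C^m}.
$$
\end{lemma}

Our construction up to time $t$ uses only the restriction of $\eta$ to $[0,t]$. Hence, expanding \eqref{1.9} in the real trigonometric basis, we obtain a sum of this form. (We set $c_\iota=0$ on paths that violate the bound in (i) on $[0,r_\iota]$.) It has at most $TK^C$ terms, with $c\le K^C\sigma$ and $\|\varphi_\iota\|_{C^m}\le K^C$. So the distance in (b) is at most $TK^C\sigma\le K^{C+1}N_0^{-1/8}$. For large $b'$, this is less than $R^{-2}$.
\end{proof}

\section{Proof of the Main Theorem}\label{S:2}

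We first estimate the exit time from a ball for Eq.~\eqref{1.1}, with periodic or Dirichlet boundary conditions.

\begin{theorem}\label{T:2.1}
Let $d,p,m\ge1$ be integers, let $\kappa\in\R$, and let $s$ be as in \eqref{1.2}. There are integers $\beta,R_0\ge1$ with the following property. If $R\ge R_0$ and $\eta$ satisfies Condition ${\rm H}(R,R^\beta)$, then
$$
\pP\{\tau_R>R^\beta\}\le R^{-1}
$$
for any $\psi_0\in H^s$ with $\|\psi_0\|\ge R^{-1}$.
\end{theorem}

\begin{proof}
We may assume that $\|\psi_0\|_s<R$. We fix $b$ and $b'$ as in Proposition~\ref{P:1.3} and define $\beta$ by $T=R^\beta$, where $T$ is given by \eqref{1.6}. By properties (a) and (b), for any $y_0\in\CC$,
$$
\pP\{\tau_R>T\}\le2R^{-2}+\sum_{v\in\VV}\pP\{y(\cdot\,;y_0,\eta,v)\text{ is confined}\}.
$$
The right-hand side involves only the original potential and deterministic kicks, and the sum vanishes for $y_0\notin\aA$. We average over $y_0\in\CC$ and apply Proposition~\ref{P:1.2}:
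$$
\pP\{\tau_R>T\}\le2R^{-2}+|\VV|\,\frac{\vol(\aA)}{\vol(\CC)}\,\exp(-RN_0^d).
$$
Now $|\VV|\le(1+2DT/h)^{2D}$, $\vol(\aA)\le(6R)^D$, $\vol(\CC)=(2\sigma)^D$, and $D\le CN_0^d$. So the last term is at most $\exp\big(N_0^d(C\log N_0-R)\big)$. Since $\log N_0=bb'\log R$, it is less than $R^{-2}$ for large $R$.
\end{proof}

\begin{corollary}\label{C:2.2}
Let $\gamma=(2\beta)^{-1}$, and let $\eta$ be a random potential on $\R_+\times\T^d$. Assume that there is $L>0$ such that Condition ${\rm H}(R,T)$ holds whenever $R\ge LT^\gamma$. Then, for any non-zero $\psi_0\in H^s$, almost surely,
$$
\sup_{0\le t\le T}\|\psi(t)\|_s\ge T^\gamma\quad\text{for all sufficiently large $T$}.
$$
\end{corollary}

\begin{proof}
Theorem~\ref{T:2.1} applies with $R=2^j$ for all large $j$. By the Borel--Cantelli lemma, almost surely $\tau_{2^j}\le2^{j\beta}$ for all large $j$. If $2^{j\beta}\le T<2^{(j+1)\beta}$, then the supremum is at least $2^j\ge\frac12T^{2\gamma}$, which exceeds $T^\gamma$ for large $T$.
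\end{proof}

\begin{proof}[Proof of the Main Theorem]
We extend $\psi$ to an odd function and $\eta$ to an even function on $\T$. The series \eqref{0.3} can be differentiated $q+1$ times on each interval $[n-1,n]$. Its terms, multiplied by $\sin^q(\pi t)$, vanish at integer times together with $q$ time derivatives. Hence $\eta$ is bounded in $C^1(\R_+;H^1)$ by a deterministic constant. Property (ii) is clear.

To check (iii), let $m=2q+7$, and let $\varphi\in C_0^\infty((n-1,n)\times\T)$ be even in $x$. By Taylor's formula at $t=n-1$ and $t=n$, the $C^{q+7}$ norm of $\varphi/\sin^q(\pi t)$ is at most $C\|\varphi\|_{C^m}$. Its coefficients $c_{kl}$ in the basis $\sin(l\pi t)\cos(kx)$ therefore satisfy
$$
|c_{kl}|\le C\|\varphi\|_{C^m}(k+l)^{-q-7}.
$$
Adding $\varphi$ to $\eta$ amounts to shifting $\xi_{nkl}$ by $\e_n^{-1}(k+l)^{q+4}c_{kl}$. A shift by $c$ changes the uniform law on $[-1,1]$ by at most $|c|$ in total variation. Summing over $k$ and $l$, we get
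$$
\|\DD(\eta+\varphi)-\DD(\eta)\|_{\rm var}\le C\e_n^{-1}\|\varphi\|_{C^m}\le C\e^{-1}n^\gamma\|\varphi\|_{C^m}.
$$
Thus Corollary~\ref{C:2.2} applies with $d=s=1$.
\end{proof}

\begin{remark}
Examples for $d\ge2$ are obtained in the same way. In \eqref{0.3}, one takes $q\ge d$, the real trigonometric basis of potentials on $\T^d$, and any sufficiently large power in the denominator. Note that $s$ does not depend on the smoothness of the noise. On the other hand, this smoothness has to be finite: for $\kappa=0$ and a potential with all derivatives bounded, Bourgain~\cite{B-99} proved that Sobolev norms grow more slowly than any power of $t$.
\end{remark}

\begin{remark}
In the setting of the Main Theorem, let $\kappa\ge0$ or $p=1$. The energy
$$
\int\Big(|\p_x\psi|^2+\frac{\kappa}{p+1}|\psi|^{2p+2}+\eta|\psi|^2\Big)
$$
has the bounded derivative $\int\p_t\eta\,|\psi|^2$. So solutions are global and $\|\psi(t)\|_1=O(t^{1/2})$. Applying the Main Theorem to a countable dense set of initial states, we also see that, for almost every potential, the states with $\sup_{t\ge1}t^{-\gamma/2}\|\psi(t)\|_1=+\infty$ form a dense $G_\delta$ subset of $H^1_0(I)$.
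\end{remark}

\section{Appendix}\label{S:3}

\subsection{A space-time algebra}\label{S:3.1}

Here $d=1$. For a function on $[t_j,t_{j+1})\times\T$, let $\|f\|_{\WW_\alpha}$ be the infimum of
$$
\sum_n\int_\R|G_n(\omega)|\big(\lag n\rag+|\omega|^{1/2}\big)^\alpha\dd\omega
$$
over all representations $f=\sum_n\int G_n(\omega)e^{i\omega t+inx}\dd\omega$. This norm is invariant under conjugation, and $\|fg\|_{\WW_\alpha}\le2\|f\|_{\WW_\alpha}\|g\|_{\WW_\alpha}$ for $0\le\alpha\le1$.

Let $1/2<r\le1$, and assume that $e^{-it\Delta}f$ is bounded and Lipschitz in $H^r$ with constant $R^C$. We extend it by constants in time and multiply it by a smooth cutoff of unit scale. The Plancherel theorem gives
\begin{equation}\label{3.1}
f(t)=\int_\R e^{i\omega t}e^{it\Delta}f^\omega\,\dd\omega,\qquad\int_\R\lag\omega\rag^2\|f^\omega\|_r^2\,\dd\omega\le R^C .
\end{equation}
Since $\lag n\rag+|\omega-n^2|^{1/2}\le C\lag n\rag\lag\omega\rag^{1/2}$, the Cauchy--Schwarz inequality implies
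\begin{equation}\label{3.2}
\|f\|_{\WW_\alpha}\le R^C\qquad\text{for any fixed }\alpha\in[0,r-1/2).
\end{equation}
The same bound holds if $f$ itself is bounded and Lipschitz in $H^r$. We shall also use the elementary inequalities
\begin{equation}\label{3.3}
\sum_{k\in\Z}\frac1{\lag k^2+(n-k)^2+\omega\rag}\le C,\qquad\sum_{|k|\le N}\frac1{\lag k^2-(k-n)^2+\omega\rag}\le C\log N.
\end{equation}
They are uniform in $\omega\in\R$ and $n\in\Z$, with $n\ne0$ in the second one. The first follows by completing the square. The second holds because the integers $k^2-(k-n)^2$ are distinct.

\subsection{Proof of Lemma \ref{L:1.4}}\label{S:3.2}

The function $e=P_N\psi-u$ vanishes at $t_j$ and satisfies
$$
i\p_te=-\Delta e+P_N(F(\psi)-F(u)).
$$

{\it Step 1. The case $d\ge2$.} We have $\|F(\psi)-F(u)\|\le CR^{2p}(\|e\|+RN^{-s})$. Hence $\|e\|\le R^CN^{-s}$, and for any $N\in[N_0,2N_0]$,
$$
|e|_1\le R^CN_0^{d/2-s}=R^C\sigma N_0^{-\nu}.
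$$

{\it Step 2. The case $d=1$.} Since $|F(P_N\psi)-F(u)|_1\le CR^{2p}|e|_1$, we have
$$
\epsilon_j\le2\sup_t\Big|\int_{t_j}^te^{-it'\Delta}P_N\big(F(\psi)-F(P_N\psi)\big)\dd t'\Big|_1 .
$$
We write
$$
F(\psi)-F(P_N\psi)=f\,P_N^\perp\psi+f'\,\overline{P_N^\perp\psi},
$$
where $f-\eta$ and $f'$ are polynomials in $\psi$, $P_N\psi$, and their conjugates. By \eqref{3.2}, $f$ and $f'$ are bounded by $R^C$ in $\WW_{2/5}$. We insert their space-time representations, and the representation \eqref{3.1} for $\psi$ with $r=1$.

Let us fix the space frequency $n$ of $f$ or $f'$ and both time frequencies. An output frequency $|k|\le N$ comes from a single frequency $|l|>N$ of $\psi$, namely $l=k-n$ for $f$ and $l=n-k$ for $f'$. In particular, $n\neq0$ and $|l|\le N+|n|$. The time integral is bounded by a constant times the corresponding term in \eqref{3.3}. So the sum over $k$ is at most $C\log N\,\sup_l|\psi^\omega_l|$, the supremum being taken over $N<|l|\le N+|n|$.

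For $|n|>N_0^{1/2}$, we gain a factor $N_0^{-1/5}$ from the weight in $\WW_{2/5}$, and we use the bound $|\psi_l^\omega|\le N_0^{-1}\|\psi^\omega\|_1$. For $|n|\le N_0^{1/2}$, only a narrow band of frequencies $l$ contributes. We obtain
\begin{gather*}
\epsilon_j\le R^C\log N_0\,\big(N_0^{-6/5}+S_j(N)^{1/2}\big),\\
S_j(N)=\int_\R\lag\omega\rag^2\sum_{N<|l|\le N+\sqrt{N_0}}|\psi^\omega_l|^2\,\dd\omega .
\end{gather*}
By \eqref{3.1}, the average of $S_j(N)$ over the integers $N\in[N_0,2N_0]$ is at most $R^CN_0^{-5/2}$. Hence the average of $\epsilon_j^2$ is at most
$$
R^CN_0^{-12/5}\log^2N_0\le R^C\sigma^2N_0^{-2\nu}.
$$
We sum over $j$, take the expectation, and choose the value of $N$ for which the result is smallest. \qed

\subsection{Proof of Lemma \ref{L:1.5}}\label{S:3.3}

By \eqref{1.11}, we have $\|\sA\|_*+\|\sB\|_*\le R^C$. The matrix of $\sB$ is
\begin{equation}\label{3.4}
\sB_{kl}=\sum z_{n_1}g_{n_2}z_{n_3},\qquad|k|,|l|\le N,
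\end{equation}
where the sum is over $n_1+n_2+n_3=k+l$ with $|k-n_1|>K$ and $|l-n_3|>K$. The map $\sZ\mapsto\Lambda\sZ+\sZ\Lambda$ multiplies the entries by $\lambda_{kl}=\lag k\rag^2+\lag l\rag^2$. In the Dirichlet case, all the operators below commute with the reflections of the coordinates, so they preserve $H_N$.

\smallskip
{\it Step 1. The case $d=1$.} We define
$$
\sZ_{kl}(t)=i\int_0^te^{-(1+i\lambda_{kl})(t-t')}\,\sB_{kl}(t')\,\dd t'.
$$
Then $\sE(\sZ)=-i\sZ-\sA\sZ-\sZ\sA+\sZ\sB\sZ$. So it suffices to prove that $\Sigma(\sZ)\le R^CK^{-1/16}$.

Let us consider the contribution of one interval $[t_{j'},t_{j'+1})\cap[0,t]$. By \eqref{3.2} with $r=\rho=5/8$, the functions $z$ and $g$ are bounded there by $R^C$ in $\WW_{1/16}$. We insert their representations into \eqref{3.4} and fix the frequencies $(n_1,\omega_1)$, $(n_2,\omega_2)$, $(n_3,\omega_3)$, with sum $(n,\omega)$. Then $l=n-k$, and the time integral is at most
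$$
Ce^{-(t-t_{j'})}\lag\lambda_{kl}+\omega\rag^{-1}.
$$
By \eqref{3.3}, the sum of $\lag\lambda_{kl}+\omega\rag^{-1}$ over $k$ is bounded. If $|n_1|>K/2$ or $|\omega|>K^2/8$, the weights in $\WW_{1/16}$ provide a factor $CK^{-1/16}$. Otherwise $|k|>K/2$ and $\lambda_{kl}+\omega\ge k^2/2$, so the sum is at most $C/K$. Finally, the summation over $j'$ costs a factor $C/h\le R^C$.

\smallskip
{\it Step 2. The case $d\ge2$: reduction.} Let $\sA^0$, $\sB^0$, and $\sE^0$ be defined as $\sA$, $\sB$, and $\sE$, with $y$ and $u$ replaced by $\psi$ and with $\varphi=0$. By \eqref{1.11} and Lemma~\ref{L:1.4}, for large $b'$,
$$
|y-\psi|_1+|u-\psi|_1+|\varphi|_1\le CN^d\sigma .
$$
Hence $\|\sA-\sA^0\|_*+\|\sB-\sB^0\|_*\le R^CN^d\sigma$. The matrices have at most $CN^d$ rows. So, if $\|\sZ\|_*\le R^C$, then
$$
\Sigma\big(\sE(\sZ)-\sE^0(\sZ)\big)\le R^CN_0^{2d}\sigma=R^CN_0^{-\nu}.
$$
It is therefore enough to prove the lemma with $\sE^0$ in place of $\sE$.

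\smallskip
{\it Step 3. Iteration.} We set $\sZ_0=0$ and $\sZ_{n+1}=\sZ_n+\sD_n$, where $\sD_n$ is obtained from $\sE_n=\sE^0(\sZ_n)$ by dividing the entries by $\lambda_{kl}$. All these operators are symmetric and antilinear. We have $\sE_0=\sB^0$ and
\begin{equation}\label{3.5}
\sE_{n+1}=i\p_t\sD_n-\sA^0\sD_n-\sD_n\sA^0+\sD_n\sB^0\sZ_{n+1}+\sZ_n\sB^0\sD_n .
\end{equation}
We shall take $\sZ=\sZ_d$. It is a function of $\psi(t)$, $\eta(t)$, and their time derivatives.

For $0\le\alpha\le\mu$, let $\|\sX\|_{\alpha,\mu}$ be the norm $\|\cdot\|_*$ of the matrix
$$
(\lag k\rag+\lag l\rag)^\alpha\,\lag|k|-|l|\rag^{\mu-\alpha}\,\sX_{kl}.
$$
Up to constants, it is non-decreasing in $\alpha$ and $\mu$, and
$$
\|\sX\sX'\|_{\alpha,\mu}+\|\sX'\sX\|_{\alpha,\mu}\le C\|\sX\|_{\alpha,\mu}\|\sX'\|_{0,\mu}.
$$
Division by $\lambda_{kl}$ increases both indices by two.

Differentiating \eqref{1.1} and using (i), we get $\|\p_t^r\psi\|_{s-2r}\le R^C$ for $r\le d$. Since $s-2r=(2d-2r)+d/2+2\nu$, the operators $\p_t^r\sA^0$ and $\p_t^r\sB^0$ are bounded by $R^C$ in the norm $\|\cdot\|_{0,2d-2r}$. By induction on $n$, formula \eqref{3.5} gives
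\begin{equation}\label{3.6}
\|\p_t^r\sE_n\|_{2n,\,2d-2r}+\|\p_t^r\sD_n\|_{2n+2,\,2d-2r+2}\le R^C,\qquad r+n\le d.
\end{equation}

\smallskip
{\it Step 4. Smallness.} In \eqref{3.4}, either $|k|\ge K/2$, and then $\lambda_{kl}\ge K^2/4$, or $|n_1|>K/2$. We have $|P_{K/2}^\perp\p_t^r\psi|_1\le R^CK^{-2\nu}$ for $r\le d$. Hence, with $\theta=\min\{1,\nu\}$,
$$
\|\p_t^r\sD_0\|_*\le R^CK^{-2\theta},\qquad r\le d.
$$
Every term in \eqref{3.5} contains $\sD_n$. So, by induction, the same bound holds for $\p_t^r\sE_n$ and $\p_t^r\sD_n$ when $n\ge1$ and $r+n\le d$. In particular, it holds for $\sZ_d$ and $\sE_d$. Combining it with \eqref{3.6} for $n=d$ and summing over the rows, we get
$$
\Sigma(\sE_d)\le R^C\sum_{k\in\Z^d}\min\{K^{-2\theta},\lag k\rag^{-2d}\}\le R^CK^{-\theta}.
$$
This completes the proof. \qed

\subsection{Proof of Lemma \ref{L:1.6}}\label{S:3.4}

Let $\ell=\DD(\eta)$. For a Borel map $\Theta:\XX\to\XX$, we set $\delta(\Theta)=\|\Theta_*\ell-\ell\|_{\rm var}$. Taking images does not increase the total variation, so
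\begin{equation}\label{3.7}
\delta(\Theta\circ\Theta')\le\delta(\Theta)+\delta(\Theta').
\end{equation}

{\it Step 1. One term.} Let $\Theta_\iota(\zeta)=\zeta+c_\iota(\zeta)\varphi_\iota$. The binary expansion gives
$$
c_\iota=-c+c\sum_{n\ge0}2^{-n}{\mathbf 1}_{B_n},
$$
where the Borel sets $B_n$ are invariant under translations along $\varphi_\iota$. If $B$ is such a set, the map $\zeta\mapsto\zeta+c'{\mathbf 1}_B(\zeta)\varphi_\iota$ takes $\ell$ to
$$
\ell+{\mathbf 1}_B\big(\DD(\eta+c'\varphi_\iota)-\ell\big).
$$
By (iii), it changes $\ell$ by at most $|c'|R\|\varphi_\iota\|_{C^m}$. The map $\Theta_\iota$ is a pointwise limit of compositions of these maps, and the total variation is lower semicontinuous under weak convergence. Hence \eqref{3.7} gives $\delta(\Theta_\iota)\le3cR\|\varphi_\iota\|_{C^m}$.

{\it Step 2. Composition.} Let us apply the maps $\Theta_\iota$ in the order of decreasing $r_\iota$. When $\Theta_\iota$ is applied, the path has not yet been modified on $[0,r_\iota]$. So the composition takes $\eta$ to $\eta+\varphi$, and the lemma follows from \eqref{3.7}. \qed

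\end{document}
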